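\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\bc}{bc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title{Bases and projections in finite dimensional complemented subspaces of $L_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We prove that for $1<p<\infty$, $p\neq2$, there are uniformly complemented finite dimensional
  subspaces of $L_p$ whose basis constants tend to infinity.
  The obstruction is an almost multiplicative functional on the algebra of operators which is small
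  on operators of rank one.
  We obtain it from a randomly twisted adjacency operator on a directed expander of large girth.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

\noindent
Let $E$ be a real or complex normed space of finite dimension $k$, and let $\cL(E)$ be the algebra
of operators on $E$.
A basis $e_1,\dots,e_k$ of $E$ determines the partial sum projections
\begin{equation*}
  P_j\Big(\sum_{i=1}^k a_ie_i\Big)=\sum_{i=1}^j a_ie_i,\qquad 0\le j\le k.
\end{equation*}
The basis constant of $E$ is
\begin{equation*}
  \bc(E)=\inf\max_j\|P_j\|,
\end{equation*}
where the infimum runs over all bases.
A subspace of a Banach space is $\lambda$--complemented if it is the range of a projection of norm
at most $\lambda$.
Finite dimensional complemented subspaces of $L_p$ are studied in~\cite{JS91} and surveyed
in~\cite{JS01}.

Every complemented subspace of $L_p[0,1]$, $1\le p<\infty$, has a Schauder basis.
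This is a theorem of Johnson, Rosenthal and Zippin~\cite{JRZ}, which builds on~\cite{LR}.
Its finite dimensional counterpart is the following question:
is the basis constant of a finite dimensional $\lambda$--complemented subspace of $L_p$ bounded by a
function of $p$ and $\lambda$?
The answer is positive for $p=2$, and also for $\lambda=1$, when the subspace is isometric to
$\ell_p^k$, see~\cite{Ando}.
For arbitrary normed spaces the question is the finite dimensional basis problem, which
Gluskin~\cite{Gluskin} and Szarek~\cite{Sz83} solved in the negative.
Such examples can be found inside $L_p$ for $p>2$, see~\cite{Sz87}, but the construction provides no
uniformly bounded projections onto them.
To our knowledge, the complemented case has remained open for every $p\neq2$.

We answer the question throughout the reflexive range.

\begin{thm}[\textbf{Main Theorem}]\label{thm:main}
  Let $1<p<\infty$, $p\neq2$.
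  There is a constant $\lambda_p$ with the following property.
  For all $\varepsilon>0$ and $d\in\mathbb N$ there exist $M\in\mathbb N$, a
  $\lambda_p$--complemented subspace $E$ of $\ell_p^M$ and a linear functional $\chi$ on $\cL(E)$
  such that $\chi(\Id)=1$ and
  \begin{align}
    |\chi(SS')-\chi(S)\chi(S')|&\le\varepsilon\|S\|\|S'\|
    &&\text{for all $S,S'\in\cL(E)$},\label{eq:mult}\\
    |\chi(S)|&\le\varepsilon\|S\|
    &&\text{whenever $\rank S\le d$}.\label{eq:rank}
  \end{align}
  Every such space satisfies $\bc(E)\ge(8\varepsilon)^{-1/2}$.
\end{thm}

\noindent
The functional $\chi$ also shows that $E$ is far from every Cartesian square and, in the real case,
that $E$ has no complex structure of moderate norm, see Corollary~\ref{cor:further}.
Our proof does not cover $p=1$ and $p=\infty$, and it gives no useful estimate for $\bc(E)$ in terms
of $\dim E$.

An invariant that passes to complemented subspaces cannot yield Theorem~\ref{thm:main}.
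For instance, compressing the coordinate projections of $\ell_p^M$ writes $\Id_E$ as a sum of
operators of rank at most one, all of whose subsums have norm at most $\lambda_p$.
A lower bound for the unconditional basis constant would not suffice either, since that constant
dominates $\bc(E)$.
We have to use the equations $P_j^2=P_j$, and this is what $\chi$ does.
By~\eqref{eq:mult}, each $\chi(P_j)$ is close to $0$ or to $1$.
By~\eqref{eq:rank}, these numbers move from $0$ to $1$ in small steps.
For earlier work on characters of operator algebras see~\cite{Mank}.

The construction is carried out for $p<2$ and has three parts.
\begin{enumerate}[(i)]
\item On one vector space we define norms $Z_0,\dots,Z_L$, all of them $\ell_p$--sums of Hilbert
  spaces, and an operator $T$ which is almost contractive for each of them.
  Consecutive norms are uniformly equivalent, but the Hilbertian summands of $Z_0$ are much larger
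  than those of $Z_L$.

\item We find a functional $\chi$ and a number $z$ close to $1$ such that
  \begin{equation}\label{eq:intro-loop}
    \chi(STS')\approx z\,\chi(S)\chi(S')
  \end{equation}
  for all bounded $S,S'$, and such that $\chi$ is small on the operators on $Z_L$ that factor
  through $Z_0$.

\item We combine the norms $Z_t$ into a norm of Besov type associated with $T$.
  The resulting space $E$ is well complemented in $L_p$, and a fixed power of $\Id-T$ factors
  through $Z_0$.
  This allows us to remove $T$ from~\eqref{eq:intro-loop}.
\end{enumerate}
Relation~\eqref{eq:intro-loop} has the shape of the loop equations of random matrix
theory~\cite{Gui}.
The difficulty is that it must hold for all $S$ and $S'$ at once, including those which depend on
$T$.
We show that only a sparse part of $S$ matters, and we then control all sparse matrices by a net
argument.

\subsection*{Organization of the paper}\hfill\\
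\noindent
Notation and the results we quote are gathered in Section~\ref{s:prelims}.
In Section~\ref{s:functional} we formulate the loop equation and derive the functional $\chi$ from
it.
The loop equation is proved in Section~\ref{s:loop}.
In Section~\ref{s:main} we define the space $E$ and complete the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{s:prelims}

\subsection*{Basic notation}\hfill\\
\noindent
The scalar field $\mathbb K$ is $\mathbb R$ or $\mathbb C$.
Until the duality argument in Section~\ref{s:main} we assume $1<p<2$.
We write $q$ for the conjugate exponent and put
\begin{equation*}
  \alpha=\frac1p-\frac12,\qquad
  \beta=\frac1q\Big(1-\frac p2\Big),\qquad
  \theta=1-\frac pq.
\end{equation*}
We fix an integer $R\ge\max(4,3/\beta)$.
The letter $C$ stands for constants that depend only on $p$ and may change from line to line.
The norm of an operator from $X$ to $Y$ is $\|S\|_{X\to Y}$, and $\|S\|_X=\|S\|_{X\to X}$.
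Euclidean norms are denoted by $|\cdot|$.

\subsection*{Sums of Hilbert spaces}\hfill\\
\noindent
If $a$ is a matrix and $\xi$ is a vector of independent random signs, then the Khintchine--Kahane
inequality~\cite{LO} and Jensen's inequality give
\begin{equation}\label{eq:khintchine}
  2^{-1/2}\|a\|_{\HS}\le(\mathbb E|a\xi|^p)^{1/p}\le\|a\|_{\HS}\le(\mathbb E|a\xi|^q)^{1/q}.
\end{equation}
The span of the Rademacher functions in $L_p(\{-1,1\}^k)$ is $C$--isomorphic to $\ell_2^k$ and
$C$--complemented.
Hence every finite dimensional $\ell_p$--sum of Hilbert spaces is $C$--isomorphic to a
$C$--complemented subspace of some $\ell_p^M$.

A \emph{scale of length $L$} is a family of normed spaces $Z_0,\dots,Z_L$ with the same finite
dimensional underlying vector space $H$, such that each $Z_t$ is an $\ell_p$--sum of Hilbert spaces
and
\begin{equation}\label{eq:scale}
  \|f\|_{Z_t}\le\|f\|_{Z_{t+1}}\le2^{R/2}\|f\|_{Z_t},\qquad f\in H,\ 0\le t<L.
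\end{equation}

\subsection*{Smoothing polynomials}\hfill\\
\noindent
For a polynomial $h(w)=\sum h_kw^k$ let $\|h\|_+=\sum|h_k|$.
This norm is submultiplicative.
For integers $t\ge0$ we define
\begin{equation*}
  c_t(w)=2^{-t}\sum_{k=0}^{2^t-1}w^k,\qquad b_t=1-(1-c_t^R)^R.
\end{equation*}

\begin{lem}\label{lem:poly}
  We have $b_0=1$ and $b_t(1-2^{-t})\ge2^{-R}$.
  Moreover, for all $s,t\ge0$,
  \begin{equation*}
    \|b_t\|_+\le C,\qquad
    \|(1-w)^Rb_t\|_+\le C\,2^{-Rt},\qquad
    \|b_s(1-b_t)\|_+\le C\,2^{R(t-s)}.
  \end{equation*}
\end{lem}

\begin{proof}
  We have $b_t=c_t^R\sum_{j<R}(1-c_t^R)^j$.
  Since $c_0=1$ and $c_t(1-2^{-t})=1-(1-2^{-t})^{2^t}$ lies in $[1/2,1]$, the first two assertions
  follow.
  The same formula gives the first two norm estimates, because $\|c_t\|_+=1$ and
  $\|(1-w)c_t\|_+=2^{1-t}$.
  Finally, $c_t^R$ is a convex combination of monomials of degree less than $R2^t$.
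  Thus $1-c_t^R=(1-w)h_t$ with $\|h_t\|_+\le R2^t$, and $b_s(1-b_t)=(1-w)^Rb_s\,h_t^R$.
\end{proof}

\subsection*{Random permutations and random rotations}\hfill\\
\noindent
Let $\Lambda$ be the left regular representation of the free group on $g_1,\dots,g_r$.
In the next statement $r$ is fixed, and $h$ is any noncommutative polynomial in $r$ variables and
their adjoints.

\begin{thm}\label{thm:random}
  The following statements hold.
  \begin{enumerate}[(i)]
  \item \textup{(Bordenave--Collins~\cite{BC})}
    Let $\pi_1,\dots,\pi_r$ be independent uniform permutations of $\{1,\dots,k\}$, viewed as
    matrices.
    As $k\to\infty$, the norm of $h(\pi_1,\dots,\pi_r)$ on the vectors of sum zero in $\ell_2^k$
    converges in probability to $\|h(\Lambda(g_1),\dots,\Lambda(g_r))\|$.

  \item \textup{(See~\cite{DJPP})}
    For fixed $g$, the numbers of cycles of lengths $1,\dots,g$ in the multigraph with edges
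    $\{\omega,\pi_i\omega\}$ converge jointly to independent Poisson variables.
    In particular, the probability that its girth exceeds $g$ has a positive limit.

  \item \textup{(Collins--Male~\cite{CM})}
    If $U_1,\dots,U_r$ are independent and Haar distributed in $O(N)$, then almost surely
    $\|h(U_1,\dots,U_r)\|\to\|h(\Lambda(g_1),\dots,\Lambda(g_r))\|$ as $N\to\infty$.

  \item \textup{(See~\cite[Theorem~5.17]{Meckes})}
    Let $N\ge3$, and let $F:SO(N)^r\to\mathbb R$ be $1$--Lipschitz for the $\ell_2$--sum of the
    Hilbert--Schmidt metrics.
    With respect to Haar measure, $\mathbb P(|F-\mathbb EF|>u)\le2e^{-cNu^2}$ for all $u>0$, where
    $c>0$ is absolute.
  \end{enumerate}
\end{thm}

We also use the splitting of free generators from~\cite{Haa,HP}.
In a multiple of $\Lambda$, let $Q_i^{\pm}$ be the orthogonal projection corresponding to the reduced
words that begin with $g_i^{\pm1}$.
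These $2r$ projections are mutually orthogonal, and $\Lambda(g_i)(\Id-Q_i^-)$ maps into the range of
$Q_i^+$.
Therefore
\begin{equation}\label{eq:haagerup}
  |\langle\Lambda(g_i)\xi,\eta\rangle|\le|\xi|\,|Q_i^+\eta|+|Q_i^-\xi|\,|\eta|.
\end{equation}
In particular, $\|\sum_{i\le r}\pm\Lambda(g_i)\|\le2\sqrt r$ for every choice of signs.

\section{An almost multiplicative functional}\label{s:functional}

\noindent
In this section and the next we fix $L\ge1$ and put
\begin{equation*}
  n=2^{RL},\qquad z=1-2^{-L}.
\end{equation*}
All objects will depend on a parameter $D$, which runs through the positive multiples of $n$.
We write $o(1)$ for a quantity that tends to $0$ as $D\to\infty$, with the other numerical parameters
fixed.
\emph{The convergence is always uniform in the operators involved, as long as their indicated norms
stay below a fixed bound.}

The next theorem contains everything we need to know about $T$ and $\chi$.

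\begin{thm}\label{thm:chi}
  For every $D$ there exist a scale $Z_0,\dots,Z_L$ on a space $H$, an operator $T$ on $H$ and a
  linear functional $\chi$ on $\cL(H)$ such that $\chi(\Id)=1$, $|\chi(S)|\le2^L\|S\|_{Z_L}$, and
  the following hold.
  \begin{enumerate}[(i)]
  \item $\|T\|_{Z_t}\le1+o(1)$ for $0\le t\le L$.
  \item $\chi(STS')=z\,\chi(S)\chi(S')+o(1)$ if $\|S\|_{Z_L},\|S'\|_{Z_L}\le1$.
  \item $|\chi(XY)|\le2^{1-L}+o(1)$ if $\|X\|_{Z_0\to Z_L},\|Y\|_{Z_L\to Z_0}\le1$.
  \item For fixed $d$, $\chi(S)=o(1)$ if $\|S\|_{Z_L}\le1$ and $\rank S\le d$.
  \end{enumerate}
\end{thm}

\subsection*{The loop equation}\hfill\\
\noindent
The functional $\chi$ is a power series in $z$.
Its $m$--th coefficient $\sigma_m(S)$ measures the correlation of $S$ with $T^m$.

\begin{thm}\label{thm:loop}
  For every $D$ there exist a scale $Z_0,\dots,Z_L$ on a space $H$, an operator $T$ on $H$ and
  linear functionals $\sigma_0,\sigma_1,\dots$ on $\cL(H)$ such that
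  \begin{equation}\label{eq:sigma-basic}
    |\sigma_m(S)|\le\|S\|_{Z_L},\qquad
    \sigma_0(\Id)=1,\qquad
    \sigma_m(\Id)=0\quad(m\ge1),
  \end{equation}
  and such that the following hold for all fixed $m$ and $d$.
  \begin{enumerate}[(i)]
  \item $\|T\|_{Z_t}\le1+2D^{-\alpha}$ for $0\le t\le L$.
  \item If $\|S\|_{Z_L},\|S'\|_{Z_L}\le1$, then
    \begin{equation}\label{eq:loop}
      \sigma_m(STS')=\sum_{i=0}^{m-1}\sigma_i(S)\,\sigma_{m-1-i}(S')+o(1).
    \end{equation}
  \item $|\sigma_m(XY)|\le2(m+1)n^{-\beta}+o(1)$ if $\|X\|_{Z_0\to Z_L},\|Y\|_{Z_L\to Z_0}\le1$.
  \item $\sigma_m(S)=o(1)$ if $\|S\|_{Z_L}\le1$ and $\rank S\le d$.
  \end{enumerate}
\end{thm}

\noindent
We postpone the proof to Section~\ref{s:loop}.

\begin{proof}[Proof of Theorem~\ref{thm:chi}]
  Put $\chi=\sum_{m\ge0}z^m\sigma_m$.
  By~\eqref{eq:sigma-basic} we have $\chi(\Id)=1$ and $|\chi(S)|\le2^L\|S\|_{Z_L}$.
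  Again by~\eqref{eq:sigma-basic}, the error terms in parts (ii)--(iv) of Theorem~\ref{thm:loop} are
  at most $m+3$, for every $D$.
  We may therefore multiply by $z^m$, sum over $m$ and apply dominated convergence.
  This gives (ii) and (iv) at once.
  It also gives (iii), because $\beta R\ge3$ and hence
  \begin{equation*}
    2n^{-\beta}\sum_{m\ge0}(m+1)z^m=2\cdot2^{-\beta RL}\cdot4^L\le2^{1-L}.\qedhere
  \end{equation*}
\end{proof}

\section{The uniform loop equation}\label{s:loop}

\noindent
This section is devoted to Theorem~\ref{thm:loop}.
We first construct a directed graph and attach a rotation to each of its edges.
We then prove a lemma on sums over directed paths, from which both (ii) and (iii) are derived.

\subsection{Constructing the scale and the operator $T$}\label{ss:construction}\hfill\\
\noindent
We put
\begin{equation}\label{eq:delta}
  \delta=D^{-(D+1)/\theta},\qquad g_D=D^{D+1}\delta^{-p}.
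\end{equation}

\subsubsection*{The graph}
Let $\Gamma=(\mathbb Z/2\mathbb Z)^{RL}$, a group of order $n$.
Choose subgroups $\Gamma=\Gamma_0\supset\Gamma_1\supset\dots\supset\Gamma_L=\{0\}$, each of index
$2^R$ in its predecessor.
Let $\gamma_1,\dots,\gamma_D$ be a list that contains each element of $\Gamma$ exactly $D/n$ times.

By Theorem~\ref{thm:random}(i),(ii) and~\eqref{eq:haagerup}, there are a finite set $\Omega$ and
permutations $\pi_1,\dots,\pi_D$ of $\Omega$ with two properties.
The associated multigraph has girth larger than $g_D$, and every sum $\sum_i\pm\pi_i$ has norm at
most $3\sqrt D$ on the vectors of sum zero in $\ell_2(\Omega)$.
We define
\begin{equation*}
  V=\Omega\times\Gamma,\qquad
  \rho_i(\omega,\gamma)=(\pi_i\omega,\gamma+\gamma_i),
\end{equation*}
and draw an edge $x\to y$ if $y=\rho_ix$ for some $i$.
Every vertex has $D$ incoming and $D$ outgoing edges.
The underlying undirected graph covers the graph on $\Omega$, so its girth is also larger than $g_D$.
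In particular $\#V>g_D$, and $x\to y$ excludes $y\to x$.

The operator $\sum_i\rho_i$ has norm at most $3\sqrt D$ on the vectors of sum zero in $\ell_2(V)$.
Indeed, on the component belonging to a character $\psi$ of $\Gamma$ it acts as
$\sum_i\psi(\gamma_i)\pi_i$, and for nontrivial $\psi$ this operator annihilates the constants.
Consequently, for scalar functions $u,u'$ on $V$ that are bounded by $1$ and have mean values
$\bar u,\bar u'$,
\begin{equation}\label{eq:mixing}
  \Big|\frac1{D\,\#V}\sum_{x\to y}u(x)u'(y)-\bar u\,\bar u'\Big|\le3D^{-1/2}.
\end{equation}

\subsubsection*{The scale}
Let $N$ be a large odd integer, to be chosen in Lemma~\ref{lem:rotations}, and let $H$ be the space
of functions $f:V\to\mathbb K^N$.
The sets $\{\omega\}\times(\gamma+\Gamma_t)$ are called the \emph{cells of generation $t$}.
They partition $V$, and each $\rho_i$ permutes them.
For a cell $a$ put $f_a=(\sum_{x\in a}|f(x)|^2)^{1/2}$, and define
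\begin{equation*}
  \|f\|_{Z_t}=\Big(\sum_{a\text{ of generation }t}f_a^p\Big)^{1/p}.
\end{equation*}
A cell of generation $t$ consists of $2^R$ cells of generation $t+1$.
Since $0<\alpha<1/2$, the inequalities~\eqref{eq:scale} hold.
The cells of generation $0$ have $n$ points, and $Z_L=\ell_p(V;\ell_2^N)$.

For the rest of this section, the norm $\|S\|$ of an operator on $H$ is $\|S\|_{Z_L}$.
We view $S$ as a matrix with $N\times N$ blocks $S(x,y)$, $x,y\in V$.
The normalized trace of a block is $\tr$, and
\begin{equation*}
  \tau(S)=\frac1{\#V}\sum_{x\in V}\tr S(x,x).
\end{equation*}
We call $A\in\cL(H)$ \emph{$\kappa$--sparse} if each row and each column contains at most $\kappa$
nonzero blocks, and each block has operator norm at most $\kappa$.
Schur's test then gives $\|A\|\le\kappa^2$.

\subsubsection*{The operators}
Given a matrix $U_{xy}\in SO(N)$ for each edge $x\to y$, we define
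\begin{equation*}
  (\cU f)(y)=\sum_{x\,:\,x\to y}U_{xy}f(x),\qquad
  T=D^{-1/p}\,\cU,\qquad
  W=D^{-1/q}\,\cU^*.
\end{equation*}
Thus $(Wf)(x)=D^{-1/q}\sum_{y:\,x\to y}U_{xy}^*f(y)$.
The functionals of Theorem~\ref{thm:loop} are
\begin{equation*}
  \sigma_m(S)=\tau(W^mS)\quad\text{for $0\le m\le D$},\qquad
  \sigma_m=0\quad\text{for $m>D$}.
\end{equation*}
For $m<0$ we use the conventions $W^m=0$ and $\sigma_m=0$.

It remains to choose the rotations.
The second assertion of the next lemma is an estimate of quantum expander type, compare~\cite{Has}.
We prove it by comparing a probability with the size of a net of operators, as is done
in~\cite{Gluskin,Sz83}.

\begin{lem}\label{lem:rotations}
  The integer $N$ and the matrices $U_{xy}$ can be chosen so that the following hold.
  \begin{enumerate}[(i)]
  \item $\|T\|_{Z_t}\le1+2D^{-\alpha}$ for $0\le t\le L$.
  \item For all $\kappa\in\mathbb N$ and all $\kappa$--sparse $A$ and $B$,
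    \begin{equation*}
      |\tau(BWAT)-\tau(A)\tau(B)|\le C\kappa^5D^{-1/2}.
    \end{equation*}
  \end{enumerate}
\end{lem}

\begin{proof}
  Take the $U_{xy}$ independent and Haar distributed in $SO(N)$.
  We keep the graph fixed and show that each assertion holds with probability tending to $1$ as
  $N\to\infty$ through odd values.

  (i)
  We claim that, with probability tending to $1$, all $f,g\in H$ satisfy
  \begin{equation}\label{eq:free}
    \begin{split}
      \sum_{x\to y}|\langle U_{xy}f(x),g(y)\rangle|
      &\le\sum_y|g(y)|\Big(\sum_{x\,:\,x\to y}|f(x)|^2\Big)^{1/2}\\
      &\quad+\sum_x|f(x)|\Big(\sum_{y\,:\,x\to y}|g(y)|^2\Big)^{1/2}+\max|f|\max|g|.
    \end{split}
  \end{equation}
  This inequality does not change when a matrix $U$ is replaced by $(\det U)U$.
  As $N$ is odd, we may therefore prove the claim for Haar matrices in $O(N)$.

  Fix an outcome for which Theorem~\ref{thm:random}(iii) holds for all polynomials.
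  Suppose that~\eqref{eq:free} fails for infinitely many $N$, with vectors normalized by
  $\max|f|=\max|g|=1$.
  Along these $N$ we form a Hilbert space ultraproduct.
  On it, the $U_{xy}$ define a representation of the free group on the set of edges, and this
  representation extends to the reduced $C^*$--algebra.
  Every positive functional on a matrix algebra over the reduced $C^*$--algebra is a weak$^*$ limit
  of finite sums of vector functionals of the regular representation.
  Hence the finitely many norms and inner products in~\eqref{eq:free} can be approximated
  simultaneously by those of vectors in a multiple of $\Lambda$.
  There, \eqref{eq:haagerup} and the Cauchy--Schwarz inequality give~\eqref{eq:free} without its
  last term.
  This contradiction proves the claim.

  Now let $\sum_af_a^p\le1$ and $\sum_ag_a^q\le1$, where $a$ runs over the cells of generation $t$.
  We apply the Cauchy--Schwarz inequality in each cell and then H\"older's inequality.
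  The first sum on the right of~\eqref{eq:free} is at most
  \begin{equation*}
    \sum_ag_a\Big(\sum_{i=1}^Df_{\rho_i^{-1}a}^2\Big)^{1/2}
    \le\sum_ag_a\Big(\sum_{i=1}^Df_{\rho_i^{-1}a}^p\Big)^{1/p}\le D^{1/p},
  \end{equation*}
  and the second is at most
  \begin{equation*}
    \sum_af_a\Big(\sum_{i=1}^Dg_{\rho_ia}^2\Big)^{1/2}
    \le D^{1/2-1/q}\sum_af_a\Big(\sum_{i=1}^Dg_{\rho_ia}^q\Big)^{1/q}\le D^{1/2}.
  \end{equation*}
  Thus $\|\cU\|_{Z_t}\le D^{1/p}+D^{1/2}+1$, which implies (i).

  (ii)
  Fix $\kappa\le\#V$ and two subsets of $V\times V$, each with at most $\kappa$ elements in every
  row and column.
  Consider the two spaces of block matrices supported on these sets, normed by the largest operator
  norm of a block.
  Each has real dimension at most $2\kappa\,\#V N^2$.
  Let $A$ and $B$ lie in the respective unit balls.
  Their norms on $\ell_2(V;\ell_2^N)$ are at most $\kappa$.
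  Since $\tau(\cU^*\cU)=D$, the quantity
  \begin{equation*}
    F(A,B)=\tau(BWAT)=D^{-1}\tau(B\,\cU^*A\,\cU)
  \end{equation*}
  is a Lipschitz function of the rotations, with constant $2\kappa^2(D\,\#V N)^{-1/2}$.
  Applying Theorem~\ref{thm:random}(iv) to its real and imaginary parts gives
  \begin{equation*}
    \mathbb P\big(|F(A,B)-\mathbb EF(A,B)|>u\big)\le4\exp\big(-c'u^2\kappa^{-4}D\,\#V N^2\big)
  \end{equation*}
  with an absolute constant $c'>0$.

  Each unit ball has a $1/4$--net with at most $9^{2\kappa\#VN^2}$ elements.
  Take $u=C\kappa^{5/2}D^{-1/2}$ with $C$ large enough.
  Outside an event of probability at most $4e^{-N^2}$, the bilinear form $F-\mathbb EF$ is then
  bounded by $u$ on the product of the nets, and hence by $2u$ on the product of the balls.
  The number of choices for $\kappa$ and the two supports does not depend on $N$.
  So, with probability tending to $1$, this bound holds for all of them.

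  For $N\ge3$ we have $\mathbb EU=0$ and $\mathbb E\,U^*aU=(\tr a)\Id$.
  Therefore
  \begin{equation*}
    \mathbb EF(A,B)=\frac1{D\,\#V}\sum_{x\to y}\tr B(x,x)\,\tr A(y,y),
  \end{equation*}
  which differs from $\tau(A)\tau(B)$ by at most $3D^{-1/2}$, by~\eqref{eq:mixing}.
  Rescaling the blocks gives (ii) for $\kappa\le\#V$.
  Larger values of $\kappa$ allow no new supports, so they are covered as well.
\end{proof}

From now on the rotations are fixed as in Lemma~\ref{lem:rotations}.

\subsection{A lemma on paths}\label{ss:paths}\hfill\\
\noindent
For a matrix $a$ with $N$ rows or $N$ columns we put $|a|_2=N^{-1/2}\|a\|_{\HS}$.
This is at most the operator norm of $a$.
A \emph{field} is a family $v=(v(x))_{x\in V}$ of $N\times K$ matrices, for some $K$, and $\|v\|_r$
is the $\ell_r$ norm of $(|v(x)|_2)_{x\in V}$.
Operators on $H$ act on fields by block multiplication.
Applying~\eqref{eq:khintchine} to $v(x)$ and to $(Sv)(x)$ gives
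\begin{equation}\label{eq:fields}
  \|Sv\|_p\le\sqrt2\,\|S\|\,\|v\|_p.
\end{equation}
In particular, the columns of $S$ are fields with $\|S(\cdot,y)\|_p\le\sqrt2\,\|S\|$.

Let $0\le m\le D$.
Because of the large girth, the $D^m$ directed paths of length $m$ from a given vertex have distinct
endpoints.
So each row of $W^m$ has exactly $D^m$ nonzero blocks, and each of them is $D^{-m/q}$ times a
rotation.
H\"older's inequality yields
\begin{equation}\label{eq:W}
  \max_x|(W^mf)(x)|\le\|f\|_{Z_L},\qquad
  \|W^mv\|_\infty\le\min\big(\|v\|_p,\ D^{-m/q}\|v\|_1\big).
\end{equation}

Next we show that $W$ undoes $T$, in the sense that
\begin{equation}\label{eq:WT}
  \max_x\big|\big((W^mT-W^{m-1})f\big)(x)\big|\le D^{-2\alpha}\|f\|_{Z_L}.
\end{equation}
The value $(W^mTf)(x)$ is a sum over the walks $x=x_0\to\dots\to x_m\leftarrow y$, each with weight
$D^{-m/q-1/p}$.
For $m\ge1$, the walks with $y=x_{m-1}$ contribute exactly $(W^{m-1}f)(x)$.
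There are at most $D^{m+1}$ other walks.
They do not backtrack, so their endpoints $y$ are distinct.
Now~\eqref{eq:WT} follows from H\"older's inequality, since $1/q-1/p=-2\alpha$.
By iteration we obtain, for fixed $m,i\ge0$ and bounded $\|Y\|$,
\begin{equation}\label{eq:WTi}
  \max_{x,y}\big|(W^mT^iY-W^{m-i}Y)(x,y)\big|_2=o(1).
\end{equation}

The following lemma shows that $W^mv$ can be large in $\ell_q$ only if one of the fields $W^iv$,
$i\le m$, has a large entry.
Its proof splits a path in a tree into an ascending and a descending part, as in Haagerup's
inequality~\cite{Haa}.

\begin{lem}\label{lem:paths}
  Let $v$ be a field and $0\le m\le D$.
  There are fields $u_0,\dots,u_m$ such that
  \begin{gather}
    \|u_i\|_p\le\|v\|_p,\qquad \|W^iv-u_i\|_\infty\le2D^{-1/q}\|v\|_p,\label{eq:paths-1}\\
    \|W^mv\|_q\le\sum_{i=0}^m\|u_i\|_q+D^{-1}\|v\|_p.\label{eq:paths-2}
  \end{gather}
  Consequently, for fixed $m$ and bounded $\|v\|_p$,
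  \begin{equation}\label{eq:refined}
    \|W^mv\|_q\le(m+1)\,\|v\|_p^{p/q}\,\max_{0\le i\le m}\|W^iv\|_\infty^\theta+o(1).
  \end{equation}
\end{lem}

\begin{proof}
  Assume $\|v\|_p=1$.
  Write $v=v'+v''$, where $v'$ consists of the entries with $|v(x)|_2\ge\delta$.
  Then $\|v''\|_q\le\delta^\theta$.
  Since $W$ has norm at most $D$ with respect to $\|\cdot\|_q$, the choice~\eqref{eq:delta} gives
  \begin{equation}\label{eq:small-part}
    \|W^iv''\|_\infty\le\|W^iv''\|_q\le D^{-1},\qquad 0\le i\le m.
  \end{equation}

  Let $G$ be the set of vertices from which the support of $v'$ is reached by a directed path of
  length at most $m$.
  It has at most $D^{D+1}\delta^{-p}=g_D$ elements, so it induces a forest.
  Choose a root in each component.
  For $i\le m$ the field $W^iv'$ is supported in $G$.
  In computing it we may therefore replace $W$ by its compression to $G$.
  We write this compression as $W_\uparrow+W_\downarrow$.
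  Here $(W_\uparrow u)(x)$ is the term coming from an edge $x\to y$ where $y$ is the parent of $x$,
  and $(W_\downarrow u)(x)$ collects the terms where $y$ is a child of $x$.

  A vertex has at most one parent, $D$ incoming edges and $D$ outgoing edges.
  Hence
  \begin{equation*}
    \|W_\uparrow u\|_\infty\le D^{-1/q}\|u\|_\infty,\qquad
    \|W_\uparrow u\|_q\le\|u\|_q,\qquad
    \|W_\downarrow u\|_p\le\|u\|_p.
  \end{equation*}
  For the last estimate, H\"older's inequality bounds $|(W_\downarrow u)(x)|_2^p$ by the sum of
  $|u(y)|_2^p$ over the children $y$ of $x$.
  Moreover $W_\downarrow W_\uparrow=0$, since $x\to y$ excludes $y\to x$.
  With $u_i=W_\downarrow^iv'$ we thus have
  \begin{equation*}
    W^mv'=\sum_{i=0}^mW_\uparrow^{m-i}u_i
    \qquad\text{and}\qquad
    W^iv'-u_i=W_\uparrow W^{i-1}v'.
  \end{equation*}
  Together with~\eqref{eq:W} and~\eqref{eq:small-part}, these identities prove~\eqref{eq:paths-1}
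  and~\eqref{eq:paths-2}.
  Finally, \eqref{eq:refined} follows from $\|u_i\|_q\le\|u_i\|_p^{p/q}\|u_i\|_\infty^\theta$.
\end{proof}

For $\eta>0$, let $[S]_\eta$ be the matrix obtained from $S$ by deleting all blocks with
$|S(x,y)|_2<\eta$.

\begin{lem}\label{lem:sparse}
  Given $K,\eta>0$ there is $\kappa\in\mathbb N$ such that the following holds for all large $D$.
  If $\|S\|\le K$ and $0\le i\le D$, then $A=[W^iS]_\eta$ is $\kappa$--sparse and
  $\|A(\cdot,y)\|_p\le3K$ for all $y$.
\end{lem}

\begin{proof}
  Apply Lemma~\ref{lem:paths} to the column $v=S(\cdot,y)$, for which $\|v\|_p\le\sqrt2K$.
  For large $D$, \eqref{eq:paths-1} gives $\|W^iv-u_i\|_\infty\le\eta/2$.
  Hence $|A(x,y)|_2\le2|u_i(x)|_2$ and $\|A(\cdot,y)\|_p\le3K$.
  In particular, a column of $A$ has at most $(3K/\eta)^p$ nonzero blocks.

  By~\eqref{eq:W}, row $x$ of $W^iS$ is an operator from $Z_L$ to $\ell_2^N$ of norm at most $K$.
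  So its blocks have norm at most $K$, and
  \begin{equation*}
    \sum_y|(W^iS)(x,y)^*\xi|^q\le K^q|\xi|^q,\qquad \xi\in\mathbb K^N.
  \end{equation*}
  Averaging over sign vectors and using~\eqref{eq:khintchine}, we get
  $\sum_y|(W^iS)(x,y)|_2^q\le K^q$.
  Thus a row of $A$ has at most $(K/\eta)^q$ nonzero blocks.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:loop}}\label{ss:proof-loop}\hfill\\
\noindent
For $m\le D$, the blocks of $W^mS$ have norm at most $\|S\|$ by~\eqref{eq:W}.
For $1\le m\le D$, the diagonal blocks of $W^m$ vanish because of the girth.
This proves~\eqref{eq:sigma-basic}.
Part (i) is contained in Lemma~\ref{lem:rotations}.
If $\rank S\le d$ and $\|S\|\le1$, then $W^mS$ has at most $d$ nonzero eigenvalues, each of modulus
at most $D^m$.
Hence $|\sigma_m(S)|\le dD^m/\#V\le dD^m/g_D$, which proves (iv).

\subsection*{Operators that factor through $Z_0$}\hfill\\
\noindent
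We prove (iii).
For a cell $a$ of generation $0$, let $X(x,a)$ be the $N\times nN$ matrix formed by the blocks
$X(x,y)$, $y\in a$.
Define the $nN\times N$ matrix $Y(a,x)$ in the same way, and let $v_a$ be the field $X(\cdot,a)$.

A sign vector supported in $a$ has norm $\sqrt{nN}$ in $Z_0$, and a sign vector supported at one
vertex has norm $\sqrt N$ in $Z_L$.
Therefore~\eqref{eq:khintchine} gives
\begin{equation*}
  \|v_a\|_p\le\sqrt{2n}
  \qquad\text{and}\qquad
  \Big(\sum_a|Y(a,x)|_2^p\Big)^{1/p}\le\sqrt2.
\end{equation*}
By the first inequality in~\eqref{eq:W}, each matrix $(W^iv_a)(x)$ has operator norm at most $1$.
Thus $\|W^iv_a\|_\infty\le1$, and~\eqref{eq:refined} yields
\begin{equation*}
  \|W^mv_a\|_q\le(m+1)(2n)^{p/(2q)}+o(1).
\end{equation*}
There are only $\#V/n$ cells $a$.
By H\"older's inequality,
\begin{align*}
  |\sigma_m(XY)|
  &\le\frac1{\#V}\sum_{a,x}|(W^mv_a)(x)|_2\,|Y(a,x)|_2
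  \le\sqrt2\,\Big(\frac1{\#V}\sum_a\|W^mv_a\|_q^q\Big)^{1/q}\\
  &\le\sqrt2\,(m+1)\,n^{-1/q}(2n)^{p/(2q)}+o(1)
  \le2(m+1)n^{-\beta}+o(1).
\end{align*}

For later use we note the same computation with single vertices in place of cells.
It shows that arbitrary operators $X,Y$ satisfy
\begin{equation}\label{eq:holder}
  |\sigma_m(XY)|\le\sqrt2\,\|Y\|\,\Big(\frac1{\#V}\sum_y\|W^mX(\cdot,y)\|_q^q\Big)^{1/q}.
\end{equation}

\subsection*{The loop equation for sparse matrices}\hfill\\
\noindent
Fix $\kappa$ and $j\ge0$.
We claim that, uniformly over $\kappa$--sparse $A$ and $\|S'\|\le1$,
\begin{equation}\label{eq:loop-sparse}
  \sigma_j(ATS')=\tau(A)\,\sigma_{j-1}(S')+o(1).
\end{equation}
For $A=\Id$ this follows from~\eqref{eq:WTi}.
Replacing $A$ by $A-\tau(A)\Id$ and $\kappa$ by $2\kappa$, we may therefore assume $\tau(A)=0$.

We examine the blocks of $W^iAT$ for $i\le j$.
For $i=0$ they have norm at most $\kappa^2D^{-1/p}$.
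The columns of $AT$ satisfy $\|AT(\cdot,y)\|_1\le\kappa^2D^{1/q}$.
By~\eqref{eq:W}, it follows that $\|W^iAT(\cdot,y)\|_\infty\le\kappa^2D^{-1/q}$ for $i\ge2$.

There remains $i=1$.
Fix $\eta>0$ and put $B=[WAT]_\eta$.
By Lemma~\ref{lem:sparse}, the matrices $B$ and $B^*$ are sparse with a constant that depends only on
$p$, $\kappa$ and $\eta$.
Since $\tau(A)=0$, Lemma~\ref{lem:rotations}(ii) gives
\begin{equation*}
  \frac1{\#V}\sum_{x,y}|B(x,y)|_2^2=\tau(B^*WAT)=o(1).
\end{equation*}
A nonzero column of $B$ contributes at least $\eta^2$ to the double sum.
Hence $\|WAT(\cdot,y)\|_\infty<\eta$ for all but $o(1)\,\#V$ vertices $y$.

For these vertices, \eqref{eq:fields} and~\eqref{eq:refined} give
$\|W^jAT(\cdot,y)\|_q\le C_{\kappa,j}\,\eta^\theta+o(1)$, where $C_{\kappa,j}$ does not depend on
$\eta$ or $D$.
For the exceptional vertices, \eqref{eq:W} and~\eqref{eq:refined} give the bound
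$C_{\kappa,j}+o(1)$.
By~\eqref{eq:holder},
\begin{equation*}
  |\sigma_j(ATS')|\le\sqrt2\,C_{\kappa,j}\,\eta^\theta+o(1).
\end{equation*}
Since $\eta$ is arbitrary, \eqref{eq:loop-sparse} follows.

\subsection*{Reduction to sparse matrices}\hfill\\
\noindent
We now prove (ii).
Let $\|S\|,\|S'\|\le1$, fix $\eta>0$, and define
\begin{equation*}
  A_i=[W^iS]_\eta\quad(0\le i\le m),\qquad X=S-\sum_{i=0}^mT^iA_i.
\end{equation*}
By Lemma~\ref{lem:sparse}, the $A_i$ are $\kappa$--sparse with $\kappa=\kappa(p,\eta)$, and
$\|A_i(\cdot,y)\|_p\le3$.
For large $D$ we have $\|T^i\|\le2$ for all $i\le m$.
So~\eqref{eq:fields} gives
\begin{equation}\label{eq:X-columns}
  \|X(\cdot,y)\|_p\le10(m+1),\qquad y\in V.
\end{equation}
It is important that this bound does not depend on $\eta$.

Let $0\le l\le m$.
By~\eqref{eq:WTi}, the blocks of $W^lX$ agree up to $o(1)$ with those of
$W^lS-\sum_{i\le l}W^{l-i}A_i$.
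For $i<l$ we have $\|W^{l-i}A_i(\cdot,y)\|_\infty\le\kappa^2D^{-1/q}$ by~\eqref{eq:W}.
What remains is $W^lS-A_l$, and by the definition of $A_l$ we conclude that
\begin{equation}\label{eq:X-blocks}
  \|W^lX(\cdot,y)\|_\infty\le\eta+o(1),\qquad y\in V.
\end{equation}
Inserting~\eqref{eq:X-columns} and~\eqref{eq:X-blocks} into~\eqref{eq:refined}
and~\eqref{eq:holder}, we obtain
\begin{equation*}
  |\sigma_m(XTS')|\le C_m\eta^\theta+o(1),
\end{equation*}
where $C_m$ depends only on $m$ and $p$.

On the other hand, \eqref{eq:WTi} and~\eqref{eq:loop-sparse} give
\begin{equation*}
  \sigma_m(T^iA_iTS')=\sigma_{m-i}(A_iTS')+o(1)=\tau(A_i)\,\sigma_{m-1-i}(S')+o(1).
\end{equation*}
Also $|\tau(A_i)-\sigma_i(S)|\le\eta$, since $|\tr a|\le|a|_2$ for every block $a$.
Summing over $i$ and recalling that $\sigma_{-1}=0$, we arrive at
\begin{equation*}
  \Big|\sigma_m(STS')-\sum_{i=0}^{m-1}\sigma_i(S)\sigma_{m-1-i}(S')\Big|
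  \le C_m\eta^\theta+m\eta+o(1).
\end{equation*}
As $\eta$ is arbitrary, this is~\eqref{eq:loop}, and Theorem~\ref{thm:loop} is proved.\qed

\section{Complemented subspaces with large basis constants}\label{s:main}

\noindent
We are ready to prove the main theorem, whose statement we recall.

\begin{thm*}[\textbf{Main Theorem~\ref{thm:main}}]
  Let $1<p<\infty$, $p\neq2$.
  There is $\lambda_p$ such that, for all $\varepsilon>0$ and $d\in\mathbb N$, some
  $\lambda_p$--complemented subspace $E$ of some $\ell_p^M$ admits a linear functional $\chi$ on
  $\cL(E)$ with $\chi(\Id)=1$, \eqref{eq:mult} and~\eqref{eq:rank}.
  Every such space satisfies $\bc(E)\ge(8\varepsilon)^{-1/2}$.
\end{thm*}

\noindent
We continue with $p<2$.
Fix $L$, and take the scale, $T$ and $\chi$ from Theorem~\ref{thm:chi}.
With the polynomials $b_t$ of Lemma~\ref{lem:poly}, let $E$ be the space $H$ with the norm
\begin{equation}\label{eq:E}
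  \|f\|_E=\Big(\sum_{t=0}^L2^{tp}\,\|b_t(T)f\|_{Z_t}^p\Big)^{1/p}.
\end{equation}
Only finitely many polynomials $h$ occur below, and they do not depend on $D$.
By Theorem~\ref{thm:chi}(i) we may assume that $D$ is so large that all of them satisfy
\begin{equation}\label{eq:calculus}
  \|h(T)\|_{Z_t}\le2\|h\|_+,\qquad 0\le t\le L.
\end{equation}
Recall that the constants $C$ depend neither on $L$ nor on $D$.

The next proof follows the usual representation of a Besov space as a retract of a sequence space,
see~\cite[Section~6.4]{BL}.
Here the norm changes along with the frequency.

\begin{thm}\label{thm:complemented}
  The space $E$ is $C$--isomorphic to a $C$--complemented subspace of some $\ell_p^M$.
  Moreover, for all $f\in H$,
  \begin{gather}
    \|f\|_{Z_0}\le\|f\|_E\le C\,2^L\|f\|_{Z_L},\label{eq:E-1}\\
    \|b_L(T)f\|_{Z_L}\le2^{-L}\|f\|_E,\qquad
    \|(\Id-T)^Rf\|_E\le C\,\|f\|_{Z_0}.\label{eq:E-2}
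  \end{gather}
\end{thm}

\begin{proof}
  Let $Z$ be the $\ell_p$--sum of $Z_0,\dots,Z_L$.
  It is an $\ell_p$--sum of Hilbert spaces, and $Jf=(2^tb_t(T)f)_{t=0}^L$ defines an isometry from
  $E$ into $Z$.
  Put $r_t=b_{t-1}-b_{t+1}$ for $0\le t\le L$, where in this formula $b_{-1}$ is read as $1$ and
  $b_{L+1}$ as $0$.
  The sum $\sum_{t=0}^Lr_tb_t$ telescopes to $1$.
  Hence the operator
  \begin{equation*}
    Q:Z\to E,\qquad Q(g_0,\dots,g_L)=\sum_{t=0}^L2^{-t}r_t(T)g_t,
  \end{equation*}
  satisfies $QJ=\Id$, and $JQ$ is a projection onto $J(E)$.

  The $(s,t)$ entry of $JQ$ is $2^{s-t}(b_sr_t)(T):Z_t\to Z_s$.
  We estimate it by Lemma~\ref{lem:poly}, \eqref{eq:scale} and~\eqref{eq:calculus}.
  For $s\le t$ its norm is at most $C2^{s-t}$.
  For $s>t$ we have $t+1\le L$, and we write $r_t=(1-b_{t+1})-(1-b_{t-1})$.
  Since $R\ge4$, the norm is then at most
  \begin{equation*}
    C\,2^{s-t}\,2^{-R(s-t)}\,2^{R(s-t)/2}\le C\,2^{-(s-t)}.
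  \end{equation*}
  Young's inequality gives $\|JQ\|_Z\le C$.
  By the remark following~\eqref{eq:khintchine}, this proves the first assertion.

  The estimates~\eqref{eq:E-1} and the first half of~\eqref{eq:E-2} follow from~\eqref{eq:E}, using
  $b_0=1$ and $\|b_t\|_+\le C$.
  Finally,
  \begin{equation*}
    \|(\Id-T)^Rf\|_E\le C\sum_{t=0}^L2^t\,2^{-Rt}\,2^{Rt/2}\|f\|_{Z_0}\le C\|f\|_{Z_0}.\qedhere
  \end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  \emph{The functional on $\cL(E)$.}
  Let $\|S\|_E,\|S'\|_E\le1$.
  By~\eqref{eq:scale} and~\eqref{eq:E-1}, the norms of $S$ and $S'$ on $Z_L$ are bounded in terms of
  $p$ and $L$.
  So Theorem~\ref{thm:chi} applies to them, with errors $o(1)$ that are uniform in $S$ and $S'$.

  Part (ii) of that theorem, with first factor $\Id$, shows by induction on the degree that
  \begin{equation}\label{eq:symbol}
    \chi(h(T)Y)=h(z)\chi(Y)+o(1)
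  \end{equation}
  for every fixed polynomial $h$ and bounded $\|Y\|_{Z_L}$.
  Now define $h$ by $1=(1-w)^R+wh(w)$, and note that $zh(z)=1-2^{-RL}$.
  By Theorem~\ref{thm:chi}(ii) and~\eqref{eq:symbol},
  \begin{align*}
    \chi(SS')
    &=\chi\big(S(\Id-T)^RS'\big)+\chi\big(S\,T\,h(T)S'\big)\\
    &=\chi\big(S(\Id-T)^RS'\big)+(1-2^{-RL})\,\chi(S)\chi(S')+o(1).
  \end{align*}
  To estimate the first term, put $X=b_L(T)S(\Id-T)^R$.
  By~\eqref{eq:E-1} and~\eqref{eq:E-2},
  \begin{equation*}
    \|X\|_{Z_0\to Z_L}\le C\,2^{-L}
    \qquad\text{and}\qquad
    \|S'\|_{Z_L\to Z_0}\le C\,2^L.
  \end{equation*}
  Hence~\eqref{eq:symbol} and Theorem~\ref{thm:chi}(iii) give
  \begin{equation*}
    b_L(z)\,\big|\chi\big(S(\Id-T)^RS'\big)\big|=|\chi(XS')|+o(1)\le C\,2^{-L}+o(1).
  \end{equation*}
  Since $b_L(z)\ge2^{-R}$, for all large $D$ we have
  \begin{equation}\label{eq:almost}
    \big|\chi(SS')-(1-2^{-RL})\,\chi(S)\chi(S')\big|\le C\,2^{-L}.
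  \end{equation}

  Take $L$ so large that the right hand side is at most $1$, and let $\|\chi\|$ be the norm of
  $\chi$ on $\cL(E)$.
  With $S=S'$, inequality~\eqref{eq:almost} gives $\|\chi\|^2/2\le\|\chi\|+1$, so $\|\chi\|\le3$.
  We may therefore drop the factor $1-2^{-RL}$ in~\eqref{eq:almost}, at the cost of increasing $C$.
  Choosing first $L$ and then $D$ large, we obtain~\eqref{eq:mult}.
  For large $D$, Theorem~\ref{thm:chi}(iv) also gives~\eqref{eq:rank}.

  \emph{Passing to $\ell_p^M$.}
  The properties~\eqref{eq:mult} and~\eqref{eq:rank} pass to any $K$--isomorphic space, with
  $K^2\varepsilon$ in place of $\varepsilon$.
  So for $p<2$ the existence statement follows from Theorem~\ref{thm:complemented}.

  For $p>2$, take a projection $P$ of norm at most $\lambda_q$ on $\ell_q^M$ whose range $E$ is as
  above, where $q<2$ is conjugate to $p$.
  The range of $P^*$ is $\lambda_q$--complemented in $\ell_p^M$ and $\lambda_q$--isomorphic to
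  $E^*$.
  Transposition identifies $\cL(E^*)$ with $\cL(E)$, preserves norms and ranks, and reverses
  products.
  Thus $E^*$ also carries a functional of the required kind.

  \emph{The basis constant.}
  Let $0=P_0,P_1,\dots,P_k=\Id$ be projections on $E$ of norm at most $K$, with
  $\rank(P_j-P_{j-1})\le d$ for all $j$.
  The partial sum projections of a basis are of this form.
  The numbers $x_j=\chi(P_j)$ satisfy
  \begin{equation*}
    x_0=0,\qquad x_k=1,\qquad
    |x_j-x_{j-1}|\le2\varepsilon K,\qquad
    |x_j|\,|1-x_j|\le\varepsilon K^2.
  \end{equation*}
  Suppose that $\varepsilon K^2<1/8$.
  Since $K\ge1$, the steps are shorter than $1/4$.
  Hence the first $j$ with $|x_j|\ge1/4$ has $|x_j|\le1/2$.
  Then $|x_j|\,|1-x_j|\ge1/8$, a contradiction.
  Therefore $K\ge(8\varepsilon)^{-1/2}$.
\end{proof}

We close with three further consequences.
For general normed spaces, examples with the third property were found by Szarek~\cite{Sz86}.
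Note that the spaces constructed above have even dimension.

\begin{cor}\label{cor:further}
  Let $E$ be as in Theorem~\ref{thm:main}.
  \begin{enumerate}[(i)]
  \item Every Schauder decomposition of $E$ into subspaces of dimension at most $d$ has constant at
    least $(8\varepsilon)^{-1/2}$.
  \item The Banach--Mazur distance from $E$ to any space $F\oplus_pF$ is at least
    $(4\varepsilon)^{-1/2}$.
  \item In the real case, every $S\in\cL(E)$ with $S^2=-\Id$ has $\|S\|\ge\varepsilon^{-1/2}$.
  \end{enumerate}
\end{cor}

\begin{proof}
  Part (i) was shown in the last step of the preceding proof.
  If $E$ is $K$--isomorphic to $F\oplus_pF$, there are operators $S,S'$ on $E$ of norm at most $K$
  with $S^2=S'^2=0$ and $SS'+S'S=\Id$.
  By~\eqref{eq:mult}, both $|\chi(S)|^2$ and $|\chi(S')|^2$ are at most $\varepsilon K^2$.
  Hence $1=|\chi(SS')+\chi(S'S)|\le4\varepsilon K^2$, which is (ii).
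  In case (iii), \eqref{eq:mult} gives $1+\chi(S)^2\le\varepsilon\|S\|^2$.
\end{proof}

\end{document}
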